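\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\val}{val}

\title[Affine surfaces and symplectic 4-manifolds]{Affine surfaces and symplectic 4-manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a closed symplectic 4-manifold contains $n$ disjoint, homologically essential copies of the complement of four generic lines in $\CP^2$, then its minimal model has $c_1^2\ge n$.
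More generally, for a class of complements of normal crossing curves, $c_1^2$ is at least the sum of the logarithmic volumes $(K+D)^2$ of any disjoint essential pieces.
This extends the monotonicity of Kodaira dimension under symplectic sums from smooth divisors to singular ones, where it fails without a homological hypothesis.
The bound is attained for complements of line arrangements and of ample nodal curves in our class.
For these surfaces we obtain a symplectic characterization of the logarithmic volume, and we show that it is monotone and superadditive under Weinstein embeddings.
\end{abstract}

\maketitle

\section{Introduction and background}

When a projective surface degenerates to a normal crossing union of surfaces $V_i$, with double curves $D_i\subset V_i$, it breaks into the open pieces $V_i\setminus D_i$, and its Chern number $c_1^2$ is the sum of the logarithmic Chern numbers $(K_{V_i}+D_i)^2$.
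Mikhalkin's decomposition of hypersurfaces into pairs of pants~\cite{Mi} is a well-known picture of this kind.
It is natural to ask whether a single piece already constrains the whole in the symplectic category.
If a closed symplectic 4-manifold $X$ contains an affine surface $V\setminus D$ of log general type, and nothing is known about the rest of $X$, must $X$ be of general type? How large must $c_1^2$ be?

For a smooth curve $D$ one can cut $X$ along the boundary of the affine piece, which exhibits $X$ as a symplectic sum with $V$ as one summand.
The behaviour of Kodaira dimension under such sums was worked out by Usher~\cite{Us1,Us2}, Li--Yau~\cite{LY}, and Li--Zhang~\cite{LZ}.
Li~\cite[Section 5]{Li2} asks how this theory extends to open symplectic manifolds, and how it is related to logarithmic Kodaira dimension.
If $D$ has nodes, the boundary is a graph manifold and there is no symplectic cut.
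In fact the naive statement is then false: the complement of any number of generic lines in $\CP^2$ embeds symplectically in $\CC^2$, hence, after rescaling, in every symplectic 4-manifold (see~\cite[Section 1.1]{GS}).

In this paper we answer the two questions above for a large class of nodal curves. It turns out that the flexibility disappears as soon as the embedding is injective on second homology.

We first fix some conventions.
A smooth affine surface $U$ determines a deformation class of Liouville domains, and any two domains in this class embed in each other after rescaling, by homotopy equivalences~\cite[Proposition 11.8]{CE}.
By a \emph{symplectic embedding} of $U$ in $X$ we mean a symplectic embedding of some domain in the class. No exactness is required.
We call the embedding \emph{essential} if $H_2(U;\RR)\to H_2(X;\RR)$ is injective.
Closed 4-manifolds are connected, and $X_{\min}$ denotes a minimal model of $X$.
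The \emph{pair of pants} is the complement of four generic lines in $\CP^2$.

\begin{theorem}\label{pants}
If a closed symplectic $4$-manifold $X$ contains $n\ge 1$ disjoint essential pairs of pants, then $c_1^2(X_{\min})\ge n$. In particular, $X$ is of general type.
\end{theorem}

This is a 4-dimensional counterpart of the fact that a closed surface containing $n$ disjoint incompressible pairs of pants has $-\chi\ge n$.
Each copy is required to be essential on its own; there may be relations between the homology classes of different copies.
Theorem~\ref{pants} is a special case of a result for the following class of surfaces.

\begin{definition}\label{admissible}
An affine surface $U=V\setminus D$ is \emph{admissible} if $V$ is a smooth projective surface with $b_1(V)=0$, and $D$ is a singular simple normal crossing curve, of arithmetic genus $g\ge2$, none of whose nodes is separating.
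We write $\vol(U)=(K_V+D)^2$.
\end{definition}

For an admissible surface $K_V+D$ is nef (Lemma~\ref{nef}). Thus $\vol(U)$ is the usual logarithmic volume, and it is positive exactly when $U$ is of log general type.

\begin{theorem}\label{main}
Suppose that admissible surfaces $U_1,\dots,U_n$, $n\ge1$, have disjoint essential symplectic embeddings in a closed symplectic $4$-manifold $X$. Then $b_2^+(X)>1$ and
\[
c_1^2(X_{\min})\ \ge\ \vol(U_1)+\dots+\vol(U_n).
\]
\end{theorem}

Under a mild numerical assumption, which holds for instance when $D$ is ample, the bound cannot be improved.

\begin{theorem}\label{sharp}
Let $U=V\setminus D$ be admissible, with $D^2\ge -4g-4$. Then $\vol(U)$ is the smallest value of $c_1^2(X_{\min})$ among closed symplectic $4$-manifolds $X$ in which $U$ has an essential embedding.
In particular, $U$ is of log general type if and only if every such $X$ is of general type.
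\end{theorem}

Ganatra and Siegel~\cite[Question 1.3]{GS} ask for natural notions of complexity which prevent a complicated Liouville domain from embedding in a simpler one.
Our results show that the logarithmic volume is such a notion for essential embeddings, and therefore for Weinstein embeddings.

\begin{cor}\label{monotone}
Let $U$ be as in Theorem~\ref{sharp}. If admissible surfaces $U_1,\dots,U_n$ have disjoint essential symplectic embeddings in $U$, for example as Weinstein subdomains, then $\vol(U_1)+\dots+\vol(U_n)\le\vol(U)$.
\end{cor}

For line arrangements everything is combinatorial.

\begin{cor}\label{lines}
Let $U$ be the complement of $m\ge4$ lines in $\CP^2$, not all through one point, and let $t_k$ be the number of points lying on exactly $k$ of them.
The smallest value of $c_1^2(X_{\min})$ among closed symplectic $4$-manifolds containing $U$ essentially is
\[
9-5m+\sum_{k\ge2}(3k-4)\,t_k .
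\]
\end{cor}

The proof of Theorem~\ref{main} goes as follows.
Each node of $D$ gives a Lagrangian torus in the boundary of the affine piece. Since the embedding is essential, a small perturbation makes these tori symplectic.
After summing with elliptic surfaces along them, we can replace the boundary by a product $\Sigma\times S^1$, and then double the exterior of the affine piece.
The inequality is Taubes' inequality $c_1^2\ge0$ for the minimal model of the double.
The main point is to show that doubling creates no new exceptional spheres, and here the perturbation is used a second time.

Call a closed 1-form $\beta$ on a closed oriented surface \emph{hyperbolic} if all its zeros are nondegenerate saddles and the foliation $\ker\beta$ has no closed regular leaf.

\begin{theorem}\label{spheres}
Let $(X,\omega)$ be a closed symplectic $4$-manifold with $b_2^+>1$, divided into two parts by a hypersurface $H$.
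Suppose that each component of $H$ has the form $\Sigma\times S^1$, with $\Sigma$ of genus at least two, and that on it $\omega$ restricts to $\sigma+\beta\wedge d\theta$, where $\sigma$ is an area form on $\Sigma$ and $\beta$ is hyperbolic.
Then the exceptional classes of $X$ are represented by pairwise disjoint smoothly embedded spheres in $X\setminus H$.
\end{theorem}

Let us compare these results with earlier work.
McLean~\cite{ML2} obtained invariance results for logarithmic Kodaira dimension by studying punctured rational curves.
Ganatra--Siegel~\cite{GS} and Moreno--Zhou~\cite{MZ} used the number of punctures of such curves to obstruct embeddings between complements of hypersurfaces, in all dimensions.
These obstructions concern one exact embedding at a time.
Ours is special to dimension four, but it applies to non-exact embeddings and to closed targets, and it adds up over disjoint pieces.
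On the other hand, it says nothing about exact embeddings that are not essential, nor about curves with separating nodes.
Decompositions of smooth 4-manifolds into pairs of pants were studied by Golla and Martelli~\cite{GM}; we make no assumption on the complement of the pieces.

Several of our ingredients have precedents.
Perturbing essential Lagrangian tori and summing along them is Gompf's technique~\cite{Go}, and cutting and regluing a boundary along symplectic tori was used by Niederkr\"uger and Wendl~\cite{NW} to construct weak fillings.
Stipsicz~\cite{St} bounded $c_1^2$ of Lefschetz fibrations by applying Taubes' inequality to fiber sums.
Theorem~\ref{spheres} plays the role that Usher's theorem~\cite{Us1} plays for symplectic sums.
Its proof is an index count of the type used in the Viterbo--Eliashberg theorem~\cite[Section 1.7]{EGH}; the breaking of exceptional spheres along hyperbolic orbits of contact hypersurfaces was studied by Fabert~\cite{Fa}.

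\subsubsection*{Organization:}
Section~\ref{boundary} describes the boundary of an admissible surface and constructs the perturbation.
Section~\ref{regluing} deals with regluing along tori and its effect on Chern numbers.
Theorem~\ref{spheres} is proved in Section~\ref{neck}, and Theorems~\ref{pants} and~\ref{main} in Section~\ref{inequality}.
Section~\ref{optimal} contains the proofs of Theorem~\ref{sharp} and of the two corollaries.

\section{The boundary of an admissible surface}\label{boundary}

Throughout this section $U=V\setminus D$ is admissible, and $K=K_V$. Unless otherwise stated, homology has real coefficients.
Note that $D$ is connected and supports an ample divisor, because $U$ is affine.

\begin{lemma}\label{nef}
The divisor $K+D$ is nef.
\end{lemma}

\begin{proof}
The dualizing sheaf of a connected nodal curve of positive genus without separating nodes is globally generated~\cite[Theorem 3.3]{CFHR}.
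Since $H^1(V,K)=0$, all its sections extend to sections of $K+D$ on $V$.
So the base locus of $|K+D|$ lies in the affine surface $U$, and is finite.
\end{proof}

We use the standard model for the boundary of $U$; see~\cite[Section 4]{Se2} and~\cite[Theorem 5.20]{ML1}.
The deformation class of $U$ contains a Liouville domain $(W,\omega)$ which is the complement in $V$ of a plumbed neighborhood of $D$, and whose boundary decomposes as
\[
Y=\partial W=Y_0\cup P_1\cup\dots\cup P_\ell ,
\]
with one piece $P_j\cong T^2\times[0,1]$ for each node, in such a way that the following holds.
\begin{itemize}
\item[(Y1)] $Y_0$ is a principal circle bundle over the surface $D_0$ obtained from $D$ by removing a neighborhood of each node, and $\omega|_{Y_0}$ is the pullback of a positive area form $\sigma$ on $D_0$.
\item[(Y2)] The torus $T^2$ acts freely on a neighborhood of $P_j$ in $Y$, with the tori $T^2\times\{s\}$ among its orbits. The action preserves $\omega|_Y$, and it contains the circle action on the overlap with $Y_0$.
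\end{itemize}
We call $T_j=T^2\times\{\frac12\}\subset P_j$ a \emph{node torus}. Since $\omega|_Y$ is exact and invariant, it vanishes on each torus $T^2\times\{s\}$.

Smoothing the nodes of $D$ gives an embedded oriented surface $\Sigma\subset V$ of genus $g$ and self-intersection $d=D^2$.
It is the union of $D_0$ and annuli $A_1,\dots,A_\ell$, and the core $a_j$ of $A_j$ is nonseparating.
Let $W_\Sigma$ be the complement of a tubular neighborhood of $\Sigma$ in $V$.
Then $W_\Sigma$ is obtained from $W$ by attaching one 2-handle for each node, along an essential curve in $T_j$, with framing $-1$ relative to $T_j$.
This is the local statement that $\CC^2\setminus\{xy=1\}$ is obtained from $(\CC^*)^2$ by adding a nodal fiber to its torus fibration; see~\cite{Acu}.
The boundary $\partial W_\Sigma$ is a circle bundle over $\Sigma$ which extends $Y_0$.

Fix a trivialization $\theta$ of $\partial W_\Sigma$ over the complement of $A_1$, with values in $S^1=\RR/\ZZ$, such that $\sigma\wedge d\theta$ gives the boundary orientation. In this way $Y_0$ becomes a subset of
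\[
H=\Sigma\times S^1
\]
as well as of $Y$.
The torus actions give an angular coordinate $x$ on a collar of each component of $\partial D_0$. After a homotopy of $\theta$, we may assume that $(x,\theta)$ are linear coordinates on the orbits over these collars.
Choosing signs suitably, we extend $x$ to a projection $A_j\to S^1$. We also extend $\sigma$ to an area form on $\Sigma$.

\begin{example}\label{ex-pants}
For the pair of pants, $D$ consists of four lines, and its dual graph is the complete graph on four vertices. No node is separating, $\Sigma$ is a quartic of genus $3$, and $K+D$ is the class of a line. So the pair of pants is admissible, has six node tori, and has volume $1$.
\end{example}

\begin{lemma}\label{forms}
Almost every class $b\in H^1(\Sigma)$ is represented by a hyperbolic form $\beta$ such that $\beta=b_j\,dx$ near $A_j$ for all $j$, with constants $b_j\ne0$.
\end{lemma}

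\begin{proof}
Since the curves $a_j$ are nonseparating, almost every class has nonzero periods on all of them.
Fix such a class $b$. It is enough to prove the statement for almost every class in a neighborhood of $b$.

Give $\Sigma$ a metric in which each $a_j$ is the middle circle of a flat cylinder $S^1\times[-L,L]$, and which is independent of $L$ elsewhere.
The class $b$ has a representative that is constant on the cylinders and independent of $L$ elsewhere, so its harmonic representative $\beta_L$ has $L^2$-norm $O(\sqrt L)$.
On the $j$-th cylinder, the component of $\beta_L$ in the circle direction is a harmonic function with mean $b(a_j)$ on every circle.
By the $L^2$-bound, its nonconstant Fourier modes are exponentially small in $L$ along the middle circle.
Hence, for large $L$, the restriction of $\beta_L$ to each $a_j$ is nowhere zero.
Fix such an $L$. The same property then holds for the harmonic representative $\beta$ of every class near $b$.

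A harmonic form is the real part of a holomorphic 1-form. The canonical system has no base points, so for almost every class this holomorphic form has simple zeros, and then the zeros of $\beta$ are nondegenerate saddles.
Also, almost every class is injective as a homomorphism $H_1(\Sigma;\ZZ)\to\RR$.
In that case a closed regular leaf $\gamma$ of $\ker\beta$ would be null-homologous. This is impossible, because the closed form $*\beta$ is nowhere zero along $\gamma$.
Thus $\beta$ is hyperbolic.

Finally, since $\beta$ is closed and nowhere zero on $a_j$, it is a constant multiple of the differential of an angular coordinate on a thin annulus around $a_j$.
Pulling $\beta$ back by a diffeomorphism isotopic to the identity, we arrange that $\beta=b_j\,dx$ near $A_j$.
\end{proof}

The next lemma is where we use that the embeddings are essential.

\begin{lemma}\label{perturbation}
Suppose that finitely many domains as above are disjointly and essentially embedded in a closed $4$-manifold $X$.
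There is a closed $2$-form $\eta$ on $X$ such that, for each of these domains,
\begin{enumerate}
\item $\eta|_{Y_0}=\beta\wedge d\theta$, where $\beta$ is as in Lemma~\ref{forms};
\item $\eta|_{P_j}$ is $T^2$-invariant, and restricts to an area form on each torus $T^2\times\{s\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one domain $W$. For a loop $\gamma$ in $D_0$, let $T_\gamma=\gamma\times S^1\subset Y_0$. Evaluation on these tori defines a linear map $\rho\colon H^2(W)\to H^1(D_0)$.
The tube map $H_1(\Sigma)\cong H_3(V,W_\Sigma)\to H_2(W_\Sigma)$ is injective since $H_3(V)=0$, so its dual $H^2(W_\Sigma)\to H^1(\Sigma)$ is onto.
The restriction $H^2(W_\Sigma)\to H^2(W)$ is onto since only 2-handles are attached.
Therefore the image of $\rho$ equals the image $I$ of $H^1(\Sigma)\to H^1(D_0)$.

As $W$ is essential, $H^2(X)\to H^2(W)\to I$ is onto.
By Lemma~\ref{forms} and Fubini's theorem, for almost every $u\in H^2(X)$ there is a form $\beta$ as in that lemma with $\rho(u|_W)=[\beta|_{D_0}]$.
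Choose one class $u$ that has this property for all the domains.

Over the collars at the two ends of $P_j$, the form $\beta\wedge d\theta=b_j\,dx\wedge d\theta$ is pulled back from an invariant area form on $T^2$ by an equivariant projection.
The two area forms agree, since both have integral $\langle u,T_j\rangle=\pm b_j$.
So $\beta\wedge d\theta$ extends from $Y_0$ to a closed form $\eta_0$ on $Y$ that is invariant on each $P_j$.
Every component of $D_0$ has boundary, so $H_2(Y_0)$ is spanned by the tori $T_\gamma$, and $u|_Y-[\eta_0]$ comes from $H^2(Y,Y_0)=\bigoplus_jH^2(P_j,\partial P_j)$.
This group is spanned by invariant forms $f(s)\,ds\wedge\zeta$, where $f$ is a bump function and $\zeta$ is a constant 1-form on $T^2$.
Adding such forms to $\eta_0$, we get a representative of $u|_Y$ with properties (1) and (2).
These representatives, on the boundaries of all the domains, extend to a closed form on $X$ in the class $u$.
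\end{proof}

\section{Regluing along tori}\label{regluing}

For a compact oriented 4-manifold $M$ we write
\[
c(M)=2\chi(M)+3\sign(M).
\]
By Novikov additivity, $c$ is additive when manifolds are glued along whole boundary components. For a closed symplectic manifold, $c=c_1^2$.
Let $r(M)$ be the largest number of pairwise disjoint smoothly embedded spheres of self-intersection $-1$ in $M$.
An \emph{exceptional class} is the class of an embedded symplectic sphere of self-intersection $-1$.
We will use the following two results.

\begin{theorem}[Taubes~\cite{Ta}; see also~\cite{Li1,McD}]\label{taubes}
A closed symplectic $4$-manifold $X$ with $b_2^+>1$ has exactly $r(X)$ exceptional classes. They are pairwise orthogonal, and
$c(X)+r(X)=c_1^2(X_{\min})\ge0$.
\end{theorem}

\begin{theorem}[Usher~\cite{Us1}]\label{usher}
Consider a symplectic sum of closed $4$-manifolds $X_1$ and $X_2$ along surfaces $F_i\subset X_i$ of positive genus.
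If neither $X_i\setminus F_i$ contains a symplectic sphere of self-intersection $-1$, and neither $X_i$ is an $S^2$-bundle with $F_i$ as a section, then the sum is minimal.
\end{theorem}

We begin with the smooth construction.
Let $T$ be a torus in the boundary of $M$, and let $R\to D^2$ be a Lefschetz fibration with fiber $T$, with essential vanishing cycles, and with boundary monodromy $\psi\in SL_2(\ZZ)$.
Glue the part of $\partial R$ lying over an arc of $\partial D^2$ to a collar $T\times[0,1]\subset\partial M$.
We say that $M\cup R$ is obtained by \emph{attaching an elliptic piece} along $T$.
Equivalently, we attach 2-handles along essential curves on parallel copies of $T$, with framing $-1$ relative to $T$.
The new boundary is $\partial M$ cut along $T$ and reglued by $\psi$.
Every $\psi$ occurs, since positive Dehn twists generate $SL_2(\ZZ)$ as a monoid.

\begin{lemma}\label{independent}
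The number $c(M\cup R)$ depends on $R$ only through $\psi$, and it equals $c(M)$ if $\psi$ is the identity.
\end{lemma}

\begin{proof}
If $\psi$ is the identity and $R$ has critical points, then $R$ is the complement of a neighborhood of a fiber in an elliptic surface $E(k)$, by the theorem of Kas and Moishezon~\cite[Section 8.1]{GoS}.
So $M\cup R$ is a fiber sum of $M$ and $E(k)$ along a copy of $T$ pushed into the interior.
Since $c(E(k))=c(T\times D^2)=0$, we have $c(M\cup R)=c(M)$.
In general, attach a second elliptic piece with monodromy $\psi^{-1}$. This adds a cobordism $Q$ which can be chosen to depend only on $\partial M$, $T$ and $\psi$, and $c(M\cup R)+c(Q)=c(M)$.
\end{proof}

We return to the domain $W$ of Section~\ref{boundary}. The manifolds $Y$ and $H$ both consist of $Y_0$ and $\ell$ thickened tori, so $H$ is obtained from $Y$ by regluing along the node tori.

\begin{lemma}\label{volume}
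Let $W'$ be obtained from $W$ by attaching elliptic pieces along the node tori, in such a way that the identity of $Y_0$ extends to a diffeomorphism $\partial W'\to H$. Then $c(W')=\vol(U)$.
\end{lemma}

\begin{proof}
The hypothesis determines the monodromies, so by Lemma~\ref{independent} we may use any convenient pieces.
First attach the handles that turn $W$ into $W_\Sigma$.
By the choice of $\theta$, it remains to reglue along the torus over $a_1$, by the power of the Dehn twist about the circle fiber that makes the bundle $\partial W_\Sigma$ trivial.

Let $N_e$ be the disk bundle over $\Sigma$ with Euler number $e$, so that $V=W_\Sigma\cup N_d$.
Blow up $N_e$ at a point of the zero section, and remove a neighborhood $N_{e-1}$ of the proper transform of the zero section.
What remains is a cobordism from $-\partial N_e$ to $-\partial N_{e-1}$, consisting of one 2-handle attached along a circle fiber with framing $-1$.
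Thus it is an elliptic piece with a single twist, and it contributes $c(N_e)-1-c(N_{e-1})$ to $c$.
If $d\ge0$, we attach $d$ such handles, with total contribution $c(N_d)-d-c(N_0)$.
If $d<0$, we need a piece whose monodromy is inverse to that of the $|d|$ handles leading from $-\partial N_0$ to $-\partial N_d$. By Lemma~\ref{independent} its contribution is minus theirs, which gives the same formula.
Since $c(N_0)=4-4g$ and $K\cdot D=2g-2-d$, we obtain
\[
c(W')=c(W_\Sigma)+c(N_d)-d-c(N_0)=K^2-d+4g-4=(K+D)^2.\qedhere
\]
\end{proof}

Now let $T$ be a symplectic torus in a hypersurface $Y$ of a symplectic 4-manifold.
The kernel of $\omega|_Y$ is transverse to $T$, so $T$ has a collar in $Y$ on which $\omega|_Y$ is pulled back from $T$.
If we cut along $T$ and reglue by an area-preserving map $\varphi$, then $\omega|_Y$ descends to a closed 2-form on the new 3-manifold.
We denote this manifold, together with its 2-form, by $Y_\varphi$.

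\begin{prop}\label{symplectic-regluing}
Let $X=W\cup_YZ$ be a closed symplectic $4$-manifold, let $T\subset Y$ be a symplectic torus, and let $\varphi$ be an area-preserving diffeomorphism of $T$.
By a modification in a small neighborhood of $T$ one obtains a closed symplectic manifold $X'=W'\cup_{Y_\varphi}Z'$ such that
\begin{enumerate}
\item $W'$ and $Z'$ are obtained from $W$ and $Z$ by attaching elliptic pieces along $T$;
\item $b_2^+(Z')\ge2$, $c(X')=c(X)$, and $r(X')\le r(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Say that $\varphi$ is \emph{realized} by a Lefschetz fibration $R\to D^2$ as above if $R$ has a closed 2-form, K\"ahler near the critical points and positive on the fibers, such that the fiber over a boundary point is $(T,\omega)$ and the holonomy around $\partial D^2$ is $\varphi$.
Pulling back by a retraction of a collar of $\partial D^2$, we can make the form flat near $\partial D^2$, that is, locally pulled back from $T$.
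Hence realizable maps are closed under composition.
The time-one map of a Hamiltonian $h_t$ is realized on $T\times D^2$ by $\omega+d(f h_t\,dt)$, up to the sign convention for $h_t$, where $t$ is the angular coordinate on $D^2$ and $f$ is a radial cutoff function.
The model Dehn twist $\tau_a$ about an essential circle $a$ is realized by a fibration with one critical point~\cite[Section 1]{Se1}.

We claim that every $\varphi$ is realizable.
Identify $T$ with a flat torus. The quotient of its symplectomorphism group by the Hamiltonian subgroup is the affine group $T\rtimes SL_2(\ZZ)$, and products of Dehn twists give all linear parts.
If $a$ is a linear circle, replacing it by a parallel circle changes the affine class of $\tau_a$ by an arbitrary translation in the direction of $a$.
Take linear circles $a$ and $b$ meeting once. The affine class of $(\tau_a\tau_b)^{12}$ is a translation. Moving the first two of its 24 circles changes it by arbitrary translations in the directions of $a$ and $\tau_a(b)$, so it can be made any translation.
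This proves the claim. It also shows that $R$ can be chosen to contain the complement of a fiber in $E(2)$, which has $b_2^+=2$.

A neighborhood of $T$ in $X$ is a symplectic product $T\times B$, where $B$ is a disk and $Y$ is the preimage of a diameter.
Place fibrations realizing $\varphi$ and $\varphi^{-1}$ over the two halves of $B$, and glue them along the diameter.
We get a Lefschetz fibration over $B$ with a closed 2-form, which is the product $T\times B$ with the form $\omega|_T$ near $\partial B$, and which has holonomy $\varphi$ along the diameter.
Add the pullback of an area form on $B$ that is the original one near $\partial B$ and is very large where our form is not flat.
The result is symplectic, and we use it to replace $T\times B$.
This defines $X'$, and gives (1) and the bound on $b_2^+(Z')$.

Cutting along the preimage of a circle close to $\partial B$ exhibits $X'$ as a symplectic sum along $T$ of two manifolds, diffeomorphic to $X$ and to $E(k)$ with $k\ge2$. So $c(X')=c(X)$.
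In the first summand, blow down symplectic $(-1)$-spheres disjoint from $T$ until none is left. This takes $r_0\le r(X)$ steps.
By Theorem~\ref{usher}, the sum of the resulting manifold with $E(k)$ is minimal.
Since $X'$ is diffeomorphic to its blow-up at $r_0$ points, Theorem~\ref{taubes} gives $r(X')=r_0$.
\end{proof}

\section{Exceptional spheres and hyperbolic hypersurfaces}\label{neck}

In this section we prove Theorem~\ref{spheres} by stretching the neck along $H$.
The idea is that a broken sphere contains a plane, and that a plane asymptotic to a positive hyperbolic orbit has odd index.

\begin{proof}[Proof of Theorem~\ref{spheres}]
The pair $(\omega|_H,d\theta)$ is a stable Hamiltonian structure. Its Reeb field is $\partial_\theta+v$, where $v$ is the vector field on $\Sigma$ with $\iota_v\sigma=\beta$.
The nonconstant trajectories of $v$ are the regular leaves of $\ker\beta$, so none of them is periodic.
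Hence the closed Reeb orbits are the circles $\{q\}\times S^1$ over the zeros $q$ of $\beta$, and their multiple covers.
They are not contractible in $H$.
The linearization of $v$ at $q$ has nonzero real eigenvalues. So all these orbits are nondegenerate, and have Conley--Zehnder index $0$ in the constant trivialization $\tau$ of $\ker d\theta=T_q\Sigma$.

A neighborhood of $H$ is $(-\delta,\delta)\times H$ with the form $\omega|_H+dt\wedge d\theta$.
Choose a compatible almost complex structure $J$ which on this neck is invariant under translation in $t$, preserves $T\Sigma$, and maps $\partial_t$ to the Reeb field.
Let $J_k$ be obtained by lengthening the neck by $k$. It is tamed by a form deformation equivalent to $\omega$.
Let $J_\infty$ be the limiting structure on $X\setminus H$, viewed as a manifold with cylindrical ends.
We take $J$ generic outside the neck, so that for every $k\in\{1,2,\dots,\infty\}$ all somewhere injective curves that are not contained in the neck, or in the ends, are Fredholm regular.

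Since $\pi_2(H)=0$, no nonconstant $J_k$-holomorphic sphere lies in the neck. By regularity, every nonconstant $J_k$-holomorphic sphere therefore has $c_1\ge1$.
An exceptional class $e$ has nonzero Gromov--Witten invariant and $c_1(e)=1$.
So for finite $k$ it is represented by a single somewhere injective $J_k$-holomorphic sphere $S_k$, which is embedded by the adjunction formula.
The spheres in different exceptional classes are disjoint, by Theorem~\ref{taubes} and positivity of intersections.
It is enough to show that, along a subsequence, $S_k$ misses the middle of the neck.

By the compactness theorem~\cite[Theorem 10.3]{BEHWZ} (see also~\cite{CM}), a subsequence of $S_k$ converges to a holomorphic building.
Its components $u_1,\dots,u_m$ are punctured spheres in $X\setminus H$ or in $\RR\times H$.
They are the vertices of a tree, whose edges are the nodes and the matched pairs of punctures.
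Let $\val(u)$ be the valence of a component $u$ in this tree, let $p(u)\le\val(u)$ be its number of punctures, and let $c_1^\tau(u)$ be its first Chern number relative to $\tau$.
We claim that
\begin{equation}\label{vertex}
c_1^\tau(u)\ \ge\ 1-\tfrac12\val(u)
\end{equation}
for every component. There are three cases.

\begin{enumerate}
\item If $u$ is constant, then $c_1^\tau(u)=0$, and $\val(u)\ge3$ by stability.

\item Suppose that $u$ is nonconstant and lies in $\RR\times H$, or in an end of $X\setminus H$.
There the tangent bundle is $\CC\oplus T\Sigma$.
The projection of $u$ to $\Sigma$ extends continuously over the punctures to a map $S^2\to\Sigma$, which has degree zero. Hence $c_1^\tau(u)=0$.
Also $p(u)\ge2$, since $\pi_2(H)=0$ and no closed orbit is contractible.

\item Otherwise $u$ is a branched cover, of some degree $n\ge1$, of a regular somewhere injective punctured sphere $u'$.
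As all Conley--Zehnder indices vanish, the Fredholm index of $u'$ is $p(u')-2+2c_1^\tau(u')$, and it is nonnegative.
The Riemann--Hurwitz formula gives $p(u)-2\ge n(p(u')-2)$, and $c_1^\tau(u)=n\,c_1^\tau(u')$.
Thus $p(u)-2+2c_1^\tau(u)\ge0$.
\end{enumerate}
In each case~\eqref{vertex} follows.

Now sum~\eqref{vertex} over all components. The left-hand side gives $c_1(e)=1$. A tree with $m$ vertices has $m-1$ edges, so the right-hand side also gives $1$.
Therefore~\eqref{vertex} is an equality for every component, and all valences are even.
A tree with more than one vertex has a leaf, so $m=1$.
The limit is then a closed sphere in $X\setminus H$, and $S_k$ misses the middle of the neck for large $k$ in the subsequence.
We pass to further subsequences to treat the finitely many exceptional classes at the same time.
\end{proof}

\section{The volume inequality}\label{inequality}

We now put the previous sections together.

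\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that the embedded domains $W_1,\dots,W_n$ are rescaled copies of those of Section~\ref{boundary}.
Let $W$ be their union and let $Z$ be the closure of its complement, which is connected. Put $v=\vol(U_1)+\dots+\vol(U_n)$.

Take the form $\eta$ given by Lemma~\ref{perturbation}.
A node torus has nonzero homology class, because $\eta$ has nonzero integral on it. It has self-intersection zero, and its class is orthogonal to $[\omega]$.
If $b_2^+(X)$ were $1$, the orthogonal complement of $[\omega]$ would be negative definite. Hence $b_2^+(X)>1$.

Choose $\eps>0$ so small that both forms $\omega_\pm=\omega\pm\eps\eta$ are symplectic.
Consider the boundary $Y$ of one of the domains, and the corresponding product $H=\Sigma\times S^1$ with the two forms
\[
\Omega_\pm=\sigma\pm\eps\,\beta\wedge d\theta .
\]
By (Y1) and Lemma~\ref{perturbation}, the forms $\omega_\pm$ and $\Omega_\pm$ agree on $Y_0$.
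The remaining pieces, $P_j\subset Y$ and $A_j\times S^1\subset H$, are thickened tori foliated by tori on which $\omega_\pm$, respectively $\Omega_\pm$, is an area form.
In each such piece the kernel of the 2-form is transverse to these tori. Following it gives an area-preserving map from one boundary torus to the other, and this map determines the piece with its 2-form.
Consequently $(H,\Omega_\pm)$ is obtained from $(Y,\omega_\pm|_Y)$ by regluing along the node tori by area-preserving maps.

Apply Proposition~\ref{symplectic-regluing} to $(X,\omega_\pm)$, successively along all node tori of all the domains.
We obtain two closed symplectic manifolds $X_\pm=W_\pm\cup Z_\pm$ with
\[
c(X_\pm)=c(X),\qquad r(X_\pm)\le r(X),\qquad b_2^+(Z_\pm)\ge2 .
\]
The boundary of $Z_\pm$ is the disjoint union of the products $\Sigma_i\times S^1$, with the forms $\Omega_\pm$, and its orientation is the same for both signs.
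Lemma~\ref{volume} gives $c(W_\pm)=v$, so $c(Z_\pm)=c(X)-v$.

The map $(q,\theta)\mapsto(q,-\theta)$ reverses the orientation of $\Sigma_i\times S^1$ and interchanges $\Omega_+$ and $\Omega_-$.
A neighborhood of a hypersurface in a symplectic manifold is determined by the restriction of the symplectic form.
So gluing by this map produces a closed symplectic manifold
\[
\widehat X=Z_+\cup Z_-,\qquad b_2^+(\widehat X)>1,\qquad c(\widehat X)=2c(X)-2v .
\]
The gluing hypersurface satisfies the hypotheses of Theorem~\ref{spheres}.
Hence the $r(\widehat X)$ exceptional classes of $\widehat X$ are represented by disjoint spheres, each of which lies in $Z_+\subset X_+$ or in $Z_-\subset X_-$.
It follows that $r(\widehat X)\le r(X_+)+r(X_-)\le2r(X)$.
Applying Theorem~\ref{taubes} to $\widehat X$ and to $X$, we conclude that
\[
0\ \le\ c(\widehat X)+r(\widehat X)\ \le\ 2\big(c(X)+r(X)-v\big)=2\big(c_1^2(X_{\min})-v\big).\qedhere
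\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pants}]
By Example~\ref{ex-pants} and Theorem~\ref{main}, we have $b_2^+(X)>1$ and $c_1^2(X_{\min})\ge n>0$. These two conditions imply that $X$ has symplectic Kodaira dimension $2$.
\end{proof}

\section{Embeddings with the smallest Chern number}\label{optimal}

To prove Theorem~\ref{sharp}, we close up $U$ with the complement of a bisection in a rational ruled surface, which contributes no volume.

\begin{proof}[Proof of Theorem~\ref{sharp}]
In view of Theorem~\ref{main}, it is enough to embed $U$ essentially in a minimal manifold $X$ with $c_1^2(X)=\vol(U)$.

An ample divisor with support $D$ gives a K\"ahler form on $V$ with an exhausting potential on $U$, and a large sublevel set $W$ of this potential is a Liouville domain in the class of $U$.
Smoothing the nodes of $D$ in small balls, we get a symplectic surface $\Sigma$ disjoint from $W$, of genus $g$ and self-intersection $d=D^2$.
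As in Section~\ref{boundary}, the map $H_2(W)\to H_2(W_\Sigma)$ is injective.

A smooth curve of bidegree $(g+1,2)$ in $\CP^1\times\CP^1$ has genus $g$ and self-intersection $4g+4$.
Blow up $4g+4+d\ge0$ distinct points on it. We obtain a rational surface $V'$ containing the proper transform $\Sigma'$, which has self-intersection $-d$.
The class $K_{V'}+\Sigma'$ is $g-1$ times the class of a fiber of a ruling, so it is nef and has square zero.
Give $V'$ a K\"ahler form for which $\Sigma'$ has the same area as $\Sigma$, and let $X$ be the symplectic sum of $V$ and $V'$ along these surfaces~\cite{Go}. It contains $W$, and
\[
c_1^2(X)=K_V^2+K_{V'}^2+8(g-1)=(K_V+\Sigma)^2+(K_{V'}+\Sigma')^2=\vol(U).
\]

The class $e$ of a symplectic $(-1)$-sphere in $V\setminus\Sigma$ would satisfy $(K_V+D)\cdot e=-1$.
But $e$ has nonzero Gromov--Witten invariant, so it is represented by an effective divisor, and this contradicts Lemma~\ref{nef}.
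The same argument applies to $V'\setminus\Sigma'$.
Neither $V$ nor $V'$ is an $S^2$-bundle over a surface of genus $g$, as both have $b_1=0$.
By Theorem~\ref{usher}, $X$ is minimal.

Finally, $H_3(X,W_\Sigma)\cong H^1(V'\setminus\Sigma')$ vanishes, because $b_1(V')=0$ and $[\Sigma']\ne0$.
So $H_2(W_\Sigma)\to H_2(X)$ is injective, and $W$ is essential in $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{monotone}]
The given domains lie in a Liouville domain in the class of $U$. After rescaling, this domain embeds essentially in a closed manifold $X$ with $c_1^2(X_{\min})=\vol(U)$, by Theorem~\ref{sharp}.
Now apply Theorem~\ref{main} to the composite embeddings.
A Weinstein subdomain is essential because the ambient domain is obtained from it by attaching handles of index at most $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lines}]
Let $V$ be the blow-up of $\CP^2$ at the points lying on at least three of the lines, and let $D$ be the reduced preimage of the arrangement.
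Given a line $L$ of the arrangement and an intersection point $p\in L$, there is a second line through $p$, and a third line which misses $p$.
The triangle they form shows that no node of $D$ is separating.
The arithmetic genus of $D$ is the first Betti number of its dual graph. A triangle gives one cycle, and a fourth line, which meets the triangle in at least two points, gives another. So $g\ge2$ and $U$ is admissible.
Counting pairs of lines gives $m(m-1)=\sum_{k\ge2} k(k-1)t_k$. Therefore
\[
D^2=m^2-\sum_{k\ge3}(k-1)^2t_k>0
\]
and
\[
\vol(U)=(m-3)^2-\sum_{k\ge2}(k-2)^2t_k=9-5m+\sum_{k\ge2}(3k-4)t_k .
\]
The statement follows from Theorem~\ref{sharp}.
\end{proof}

We end with an example in which Theorem~\ref{main} is an equality with many pieces.

\begin{example}
Let $P=\CC\setminus\{0,1\}$. The product $P\times P$ is the complement of three horizontal and three vertical lines in $\CP^1\times\CP^1$. It is admissible, with $g=4$ and volume $2$.
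A closed surface $\Sigma_h$ of genus $h\ge2$ can be cut into $2h-2$ three-holed spheres, each with three distinct boundary curves and connected complement, so that each of them injects on first homology.
Taking products, we find $(2h-2)(2h'-2)$ disjoint essential copies of $P\times P$ in $\Sigma_h\times\Sigma_{h'}$.
Their total volume is $8(h-1)(h'-1)=c_1^2(\Sigma_h\times\Sigma_{h'})$.
By Theorem~\ref{main}, no symplectic form on this manifold admits more copies.
\end{example}

\end{document}
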